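\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,mathtools,geometry,hyperref}
\hypersetup{linkcolor=red,citecolor=blue,colorlinks=true}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\qq}{\mathbf{q}}
\newcommand{\gh}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\capa}{\operatorname{cap}}

\title{The surface tension and flow exponents of\\ percolation in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

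\maketitle

\begin{abstract}
We study Bernoulli bond percolation on $\Z^d$, $d\ge 11$, slightly above the critical point. We show that the surface tension $\sigma$ and the flow constant $\phi$ satisfy
\[
\sigma(p)\asymp\phi(p)\asymp (p-p_c)^{5/2}.
\]
We also determine, up to constants and uniformly in $L$ and $p\in[p_c,1/2]$, the logarithm of the probability that an annulus of size $L$ is not crossed.

The proof builds on Vanneuville's idea of comparing a disconnection with a decrease of the parameter by a local connection probability. This idea gives two inequalities that hold in every dimension. We complement them by an exploration at the scale of the correlation length.

As a consequence, we obtain the near-critical behaviour of the constant in the stretched exponential tail of finite clusters.
\end{abstract}

\section{Introduction}

\subsection{Surface tension and maximal flows}

Let $\Pro_p$ be the law of Bernoulli bond percolation of parameter $p$ on $\Z^d$ and let $p_c$ be the critical point. We write $|x|$ for the sup norm, $\Lambda_L=\{x\in\Z^d:|x|\le L\}$ and $\partial\Lambda_L=\Lambda_L\setminus\Lambda_{L-1}$. We let $\theta_n(p)$ be the probability that $0$ is connected to a vertex at graph distance $n$, so that $\theta_0=1$, and we let $\theta=\lim_n\theta_n$. The notation $a\asymp b$ means that $a/b$ lies between two positive constants that depend only on $d$. See \cite{Gri99} for background, including the Harris--FKG and BK inequalities.

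\smallskip

Two classical quantities measure how hard it is to cut the infinite cluster. Split $\partial\Lambda_L$ into $\partial^+\Lambda_L=\{x\in\partial\Lambda_L:x_1>0\}$ and its complement $\partial^-\Lambda_L$. The \emph{surface tension} is
\[
\sigma(p)=\lim_{L\to\infty}-\frac1{(2L)^{d-1}}\log\Pro_p\big[\partial^+\Lambda_L\nleftrightarrow\partial^-\Lambda_L\text{ in }\Lambda_L\big].
\]
Let $\Phi_L$ be the maximal number of edge-disjoint open paths in $\Lambda_L$ between the faces $\{x_1=-L\}$ and $\{x_1=L\}$. The \emph{flow constant} is
\[
\phi(p)=\lim_{L\to\infty}\frac{\E_p[\Phi_L]}{(2L)^{d-1}}.
\]
We refer to \cite{Cer06} and \cite{Kes87,RT10} for the existence of these limits. Both are positive for $p>p_c$, as a consequence of \cite{GM90}. Their critical exponents have been studied since the eighties, see \cite{ACCFR83,CC86}. Our main result identifies them in high dimensions.

\begin{theorem}\label{thm:main}
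Let $d\ge11$. For $p\in(p_c,1/2]$,
\[
\sigma(p)\asymp(p-p_c)^{5/2}\quad\text{and}\quad\phi(p)\asymp(p-p_c)^{5/2}.
\]
\end{theorem}

\begin{remark}
The hyperscaling prediction $\sigma\approx\xi^{-(d-1)}$, where $\xi=(p-p_c)^{-1/2}$ is the correlation length, is therefore false for $d\ge 11$. The reason is that a box of side $\xi$ is crossed by about $\xi^{d-6}$ clusters \cite{Aiz97}. Cutting them costs $\xi^{d-6}/\xi^{d-1}=\xi^{-5}$ per unit area.
\end{remark}

The same proof gives a finite-size statement that includes the critical point.

\begin{theorem}\label{thm:ann}
Let $d\ge11$. For $p\in[p_c,1/2]$ and $L\ge1$,
\[
-\log\Pro_p\big[\Lambda_L\nleftrightarrow\partial\Lambda_{2L}\big]\asymp L^{d-1}\big(p-p_c+L^{-2}\big)^{5/2}.
\]
\end{theorem}

\subsection{Comparing a disconnection with a decrease of $p$}

Our starting point is \cite{Van22}. There, Vanneuville explores a configuration conditioned on a disconnection event. He bounds the probability that the next edge is pivotal by the probability of an arm in the unexplored region. He deduces that the conditioning has less effect than lowering the parameter of each edge by this arm probability, and that
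\begin{equation}\label{eq:van}
\forall p\in[0,1],\ \forall m,n\ge1,\quad\theta_{2n}\big(p-2\theta_m(p)\big)\le C_0\,\theta_n(p)\,2^{-n/m},
\end{equation}
where $C_0=4\log2$ and $\theta_n=0$ for negative parameters \cite[Theorem 1.1]{Van22}.

\medskip

Our first intermediate result carries this comparison from a single pivotal edge to a minimal cut. If $\pp=(\pp_e)$, we write $\Pro_\pp$ for the product measure under which $e$ is open with probability $\pp_e$.

\begin{proposition}\label{prop:flow}
Let $(V,E)$ be a finite graph, let $S,T\subset V$ be disjoint and let $\Phi$ be the maximal number of edge-disjoint open paths from $S$ to $T$. Let $\pp\in(0,1)^E$ and $\delta\in(0,1)$. For $e=\{x,y\}$, set
\[
\vartheta_e=\max\big\{\Pro_\pp[x\leftrightarrow T],\Pro_\pp[y\leftrightarrow T]\big\}\quad\text{and}\quad\qq_e=\pp_e(1-\delta)^{\vartheta_e}.
\]
Then,
\[
\E_\pp\big[\delta^{\Phi}\big]\le\Pro_\qq[S\nleftrightarrow T].
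\]
\end{proposition}

With $1$ in place of $\vartheta_e$, this is a form of the sprinkling inequality of \cite{ACCFR83}. That version forces $\delta\lesssim p-p_c$ and loses a logarithm in Theorem \ref{thm:main}. The exponent $\vartheta_e$ will allow us to keep $\delta$ constant.

\smallskip

The second result bounds the price of a disconnection. It is obtained by lowering $p$ in nested layers, by the amounts that appear in \eqref{eq:van}.

\begin{proposition}\label{prop:layer}
Let $d\ge2$. There exists $C>0$ such that the following holds. Let $p\le1/2$, let $m\ge1$, let $R\subset\Z^d$ be finite and let $f:\Z^d\to\Z$ be $1$-Lipschitz for the graph distance. Let $\Phi$ be the maximal number of edge-disjoint open paths in $R$ from $\{f\le-6m\}$ to $\{f\ge6m\}$. Then, both $\E_p[\Phi]$ and $-\log\Pro_p[\Phi=0]$ are at most
\[
C\,\big|\{x\in R:|f(x)|\le6m\}\big|\,\sum_{k\ge1}4^{-k}\,\theta_{\lfloor m/k^3\rfloor}(p)^3.
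\]
\end{proposition}

The third result shows that Proposition \ref{prop:layer} is sharp in high dimensions. Let $R_L=([-2L,2L]\times[-L,L]^{d-1})\cap\Z^d$ and $S=\{x\in R_L:x_1\le-L\}$. We add a vertex $\gh$, joined by an edge to every $x\in R_L$ with $x_1\ge L$. Under $\Pro_{p,h}$, the edges of $R_L$ have parameter $p$ and the new edges have parameter $h$.

\begin{proposition}\label{prop:expl}
Let $d\ge11$. There exist $A,n_0\ge1$ and $c>0$ such that:
\begin{itemize}
\item For every $L\ge1$, $\Pro_{p_c}[\Lambda_L\nleftrightarrow\partial\Lambda_{2L}]\le\exp(-cL^{d-6})$;
\item If $n\ge n_0$, $L\ge100n$, $p\ge p_c+An^{-2}$ and $h\ge n^{-4}/2$, then
\[
\Pro_{p,h}[S\nleftrightarrow\gh]\le\exp(-cn^{-5}L^{d-1}).
\]
\end{itemize}
\end{proposition}

\subsection{Further remarks}

\begin{itemize}
\item The closest work is that of Gu, Hutchcroft and Li \cite{GHL26}. In the same regime, they obtain diffusivity and metric exponents and study the thresholds of slabs, using a renormalization in which spanning clusters are joined by pivotal edges. The picture behind Proposition \ref{prop:expl} is similar. For the surface tension, the failure probability of a box has to be exponentially small in the number $n^{d-6}$ of spanning clusters. To our knowledge, the exponents of $\sigma$ and $\phi$ had not been determined. The recent proof of supercritical sharpness \cite{DERST26} gives surface-order bounds on all transitive graphs, but it concerns a fixed $p>p_c$.

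\item Several other ideas are borrowed. Using the BK inequality beyond a pivotal edge goes back to \cite{Men86,AB87}. Moving a bounded distance away from a cluster to make the triangle diagram small comes from \cite{AN84}, and is related to the regular points of \cite{KN11}. The dynamic renormalization follows \cite{GM90}, and Lemma \ref{lem:arm} is the entropy argument of \cite{DM23}.

\item The assumption $d\ge11$ is used only through $d>6$ and the estimates \eqref{eq:tau}--\eqref{eq:restr} below. We do not prove that $\sigma(p)/(p-p_c)^{5/2}$ converges.
\end{itemize}

\paragraph{Organization of the paper.} In Section \ref{sec:thm}, we deduce the two theorems from the three propositions, which are proven in Sections \ref{sec:flow}, \ref{sec:layer} and \ref{sec:expl}. Section \ref{sec:cons} contains an application to finite clusters.

\section{Proof of Theorems \ref{thm:main} and \ref{thm:ann}}\label{sec:thm}

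Let $d\ge11$ and $\tau(x,y)=\Pro_{p_c}[x\leftrightarrow y]$. From now on, $c$ and $C$ are positive constants that depend only on $d$ and may change from line to line. We need three published estimates:
\begin{align}
\tau(x,y)&\le C(1+|x-y|)^{2-d}&&\text{for all $x,y$ \cite{Har08,FH17},}\label{eq:tau}\\
\theta_n(p_c)&\le Cn^{-2}&&\text{for all $n\ge1$ \cite{KN11,FH17},}\label{eq:arm}\\
\Pro_{p_c}[0\leftrightarrow x\text{ in }\Lambda_{2n}]&\ge cn^{2-d}&&\text{for all $n\ge1$ and $x\in\Lambda_n$ \cite{CH20}.}\label{eq:restr}
\end{align}
We first extend \eqref{eq:arm} slightly above $p_c$.

\begin{lemma}\label{lem:arm}
Let $m\ge1$, $p\in[p_c,1/2]$ and $h\ge0$ satisfy $p-p_c\le m^{-2}$ and $h\le m^{-4}$. Mark each vertex independently with probability $h$. With probability at least $1-Cm^{-2}$, the cluster of $0$ does not reach graph distance $m$ and contains no marked vertex.
\end{lemma}

\begin{proof}
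Explore the cluster of $0$ and its marks inside the ball of radius $m$. Let $P$ and $Q$ be the laws of this exploration at $p_c$ and at $p$. It determines the complement $F$ of the event in the statement. By \eqref{eq:tau}, the expected number of vertices found under $P$ is at most $Cm^2$. Together with \eqref{eq:arm}, this gives $P[F]\le Cm^{-2}+Chm^2\le Cm^{-2}$. By the chain rule, the relative entropy of $P$ with respect to $Q$ is at most $C(p-p_c)^2m^2\le Cm^{-2}$. Since the relative entropy dominates $\sum(\sqrt P-\sqrt Q)^2\ge(\sqrt{P[F]}-\sqrt{Q[F]})^2$, we get $Q[F]\le Cm^{-2}$.
\end{proof}

Write $\eps=p-p_c$.

\begin{proof}[Proof of the upper bounds]
Let $m\ge1$ be such that $\eps\le m^{-2}$. Lemma \ref{lem:arm} gives $\theta_j(p)\le Cj^{-2}$ for $1\le j\le m$. Hence $\theta_{\lfloor m/k^3\rfloor}(p)\le Ck^6m^{-2}$ for all $k\ge1$, and
\begin{equation}\label{eq:sum}
\sum_{k\ge1}4^{-k}\theta_{\lfloor m/k^3\rfloor}(p)^3\le Cm^{-6}.
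\end{equation}

For Theorem \ref{thm:main}, take $m=\lfloor\eps^{-1/2}\rfloor$, $R=\Lambda_L$ with $L>6m$, and $f(x)=x_1$. By Proposition \ref{prop:layer} and \eqref{eq:sum}, both $\E_p[\Phi]$ and $-\log\Pro_p[\Phi=0]$ are at most $Cm^{-5}L^{d-1}$. Since $\Phi_L\le\Phi$, we obtain $\phi(p)\le C\eps^{5/2}$. Moreover, $\partial^+\Lambda_L$ and $\partial^-\Lambda_L$ are disconnected if $\Phi=0$ and the $O(mL^{d-2})$ edges that touch $\partial\Lambda_L\cap\{|x_1|\le6m\}$ are closed. The Harris--FKG inequality then gives $\sigma(p)\le C\eps^{5/2}$.

For Theorem \ref{thm:ann}, the case $L<20$ follows by closing all the edges of $\Lambda_{2L}$. If $L\ge20$, take $m=\lfloor\min\{L/20,\eps^{-1/2}\}\rfloor$, $R=\Lambda_{2L}$ and $f(x)=|x|-\lfloor3L/2\rfloor$. Then $\Phi=0$ implies $\Lambda_L\nleftrightarrow\partial\Lambda_{2L}$, and $m^{-5}\asymp(\eps+L^{-2})^{5/2}$.
\end{proof}

\begin{proof}[Proof of the lower bounds]
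Assume first that $\eps>0$. Let $n=\max\{n_0,\lceil(2A/\eps)^{1/2}\rceil\}$, so that $n\asymp\eps^{-1/2}$, and let $h=n^{-4}$ and $L\ge100n$. Let $\Phi$ be the maximal number of edge-disjoint open paths from $S$ to $\gh$. Each of these paths contains a crossing of $\Lambda_L$, so $\Phi\le\Phi_L$. By Proposition \ref{prop:expl},
\begin{equation}\label{eq:cube}
\Pro_p[\Phi_L=0]\le\exp(-c\eps^{5/2}L^{d-1}).
\end{equation}
This implies that $\sigma(p)\ge c\eps^{5/2}$.

Next, we apply Proposition \ref{prop:flow} to $\Pro_{p,h}$ with $T=\{\gh\}$. By Lemma \ref{lem:arm} with $m=\lfloor\eps^{-1/2}\rfloor\le n$, we have $\vartheta_e\le C\eps$ for every edge $e$ of $R_L$. So there is a constant $\delta\in(0,1/2]$ such that $\qq_e\ge p_c+\eps/2\ge p_c+An^{-2}$ for these edges. The edges that contain $\gh$ satisfy $\qq_e\ge h/2$. By Jensen's inequality and Propositions \ref{prop:flow} and \ref{prop:expl},
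\[
\delta^{\E_p[\Phi_L]}\le\E_{p,h}\big[\delta^\Phi\big]\le\Pro_{p_c+\eps/2,\,h/2}[S\nleftrightarrow\gh]\le\exp(-c\eps^{5/2}L^{d-1}).
\]
Therefore, $\phi(p)\ge c\eps^{5/2}$.

It remains to consider Theorem \ref{thm:ann}. Let $L'=\lceil L/2\rceil$. Some translate of $\Lambda_{L'}$ has one face in $\Lambda_L$ and the opposite face in $\partial\Lambda_{2L}$. If $\eps>0$ and $L'\ge100n$, then $L^{-2}\le C\eps$ and we use \eqref{eq:cube} for this translate. Otherwise, $\eps\le CL^{-2}$ and we use the first item of Proposition \ref{prop:expl} together with monotonicity in $p$.
\end{proof}

\section{Proof of Proposition \ref{prop:flow}}\label{sec:flow}

A \emph{cut} is a set $U$ with $S\subset U\subset V\setminus T$. Its capacity $\capa(U)$ is the number of open edges with exactly one endpoint in $U$. By Menger's theorem, $\Phi$ is the smallest capacity of a cut. We call \emph{minimal} the cuts of capacity $\Phi$. For any two cuts,
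\[
\capa(U\cap U')+\capa(U\cup U')=\capa(U)+\capa(U')-2\,\big|\{\text{open edges from }U\setminus U'\text{ to }U'\setminus U\}\big|.
\]
So minimal cuts are stable under unions and intersections, and two of them cannot separate the endpoints of an open edge in opposite ways.

Say that an oriented open edge $(x,y)$ is \emph{tight} if some minimal cut contains $x$ but not $y$. Say that it is \emph{last} if this holds for the largest minimal cut. There are exactly $\Phi$ last edges. An open edge is pivotal, in the sense that closing it decreases $\Phi$, if and only if one of its orientations is tight, and this orientation is then unique.

\smallskip

The following lemma plays the role of the bound on the conditional pivotal probability in \cite{Van22}.

\begin{lemma}\label{lem:last}
For every $k\ge1$ and every oriented edge $(x,y)$,
\[
\Pro_\pp\big[\Phi=k,\ (x,y)\text{ is last}\big]\le\Pro_\pp[y\leftrightarrow T]\;\Pro_\pp\big[\Phi=k,\ (x,y)\text{ is tight}\big].
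\]
\end{lemma}

\begin{proof}
On the event $\{\Phi=k,\ (x,y)\text{ is tight}\}$, reveal the smallest minimal cut $U$ that contains $x$, and the states $\xi$ of the edges with at least one endpoint in $U$. Fix a possible outcome $(U,\xi)$. Let $y_1=y,y_2,\dots,y_k$ be the outer endpoints of the $k$ open edges that leave $U$, listed with multiplicity. Let $D$ be the event that there are $k$ edge-disjoint open paths in $V\setminus U$ from $y_1,\dots,y_k$ to $T$.

We claim that the outcome $(U,\xi)$ occurs if and only if the edges touching $U$ agree with $\xi$ and $D$ holds. These conditions are necessary, because each of $k$ edge-disjoint paths from $S$ to $T$ leaves $U$ exactly once. For the same reason, $\xi$ contains $k$ edge-disjoint open paths from $S$ to $y_1,\dots,y_k$, so the two conditions imply that $\Phi=k$ and that $U$ is minimal. Finally, the capacities of the cuts included in $U$ depend only on $\xi$, so $U$ is again the smallest minimal cut containing $x$. This proves the claim. In particular, the conditional law of the edges in $V\setminus U$ is $\Pro_\pp[\,\cdot\mid D]$.

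Assume in addition that $(x,y)$ is last. Then no minimal cut contains $y$, so
\[
\forall W\subset V\setminus(U\cup T),\quad\capa(U\cup W)+1_{y\notin W}\ge k+1.
\]
By Menger's theorem, there are $k+1$ edge-disjoint open paths in $V\setminus U$ from $y,y_1,\dots,y_k$ to $T$. In other words, $D$ and $\{y\leftrightarrow T\}$ occur disjointly. By the BK inequality, the conditional probability of this given $D$ is at most $\Pro_\pp[y\leftrightarrow T]$. The lemma follows by summing over $(U,\xi)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flow}]
For $z\in[0,1)$ and $\mathbf r\le\pp$, let $Z(z,\mathbf r)=\E_{\mathbf r}[z^\Phi]$, with $0^0=1$. We apply Lemma \ref{lem:last} to $\mathbf r$, multiply by $z^k$, and sum over $k$ and $(x,y)$. For $z>0$, this gives
\[
z\,\partial_zZ=\E_{\mathbf r}\big[\Phi z^\Phi\big]\le\sum_e\vartheta_e\,\E_{\mathbf r}\big[z^\Phi1_{e\text{ is open and pivotal}}\big].
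\]
Changing one edge changes $\Phi$ by at most $1$, so
\[
-\mathbf r_e\,\partial_{\mathbf r_e}Z=\frac{1-z}{z}\,\E_{\mathbf r}\big[z^\Phi1_{e\text{ is open and pivotal}}\big].
\]
Hence $\partial_zZ+\frac1{1-z}\sum_e\vartheta_e\mathbf r_e\,\partial_{\mathbf r_e}Z\le0$. This says that $z\mapsto Z(z,\mathbf r(z))$ is non-increasing on $[0,\delta]$, where
\[
\mathbf r(z)_e=\pp_e\Big(\frac{1-\delta}{1-z}\Big)^{\vartheta_e}.
\]
Since $\mathbf r(\delta)=\pp$ and $\mathbf r(0)=\qq$, we obtain $Z(\delta,\pp)\le Z(0,\qq)=\Pro_\qq[\Phi=0]$.
\end{proof}

\section{Proof of Proposition \ref{prop:layer}}\label{sec:layer}

For $k\ge1$, let
\[
m_k=\lfloor m/k^3\rfloor,\quad t_k=\theta_{m_k}(p),\quad p_k=\max\{p-2t_k,0\}\quad\text{and}\quad\Delta_k=2km_k.
\]
Also, let $p_0=p$ and $\Delta_0=m$. The sequence $(t_k)$ is non-decreasing. If $k_0$ is the first $k$ such that $m_k=0$, then $p_{k_0}=0$. By \eqref{eq:van} with $(m_k,km_k)$ in place of $(m,n)$,
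\begin{equation}\label{eq:decay}
\forall k\in\{0,\dots,k_0-1\},\quad\theta_{\Delta_k}(p_k)\le C_0\,2^{-k}\,t_{k+1}.
\end{equation}
(For $k=0$, this holds because $\theta_m(p)=t_1$.)

For $0\le k\le k_0$, let $w_k=1+\sum_{j=k}^{k_0-1}\Delta_j$, and note that $w_0\le6m$. Let $\calL_k$ be the set of edges of $R$ whose two endpoints satisfy $|f|\le w_k$. Let $\pp^{(0)}$ be constant equal to $p$, and obtain $\pp^{(k+1)}$ from $\pp^{(k)}$ by lowering the parameters in $\calL_{k+1}$ from $p_k$ to $p_{k+1}$. Under $\pp^{(k_0)}$, every edge of $\calL_{k_0}$ is closed, so $\Phi=0$ almost surely.

\medskip

Let $\pp$ lie on the segment between $\pp^{(k)}$ and $\pp^{(k+1)}$, and let $e\in\calL_{k+1}$. Let $F_e$ be the increasing event that the two endpoints of $e$ are connected to graph distance $\Delta_k$ by edge-disjoint open paths in $R$ that avoid $e$. These paths can be taken in $\calL_k$, where all the parameters are at most $p_k$. By the BK inequality and \eqref{eq:decay},
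\[
\Pro_\pp[F_e]\le C_0^2\,4^{-k}\,t_{k+1}^2.
\]
If opening $e$ increases $\Phi$, then $e$ lies on a path from $\{f\le-6m\}$ to $\{f\ge6m\}$ whose other edges are open, so $F_e$ holds. Thus $\partial_{\pp_e}\E_\pp[\Phi]\le\Pro_\pp[F_e]$. As in \cite{Van22}, the Harris--FKG inequality also allows us to drop a conditioning on the disconnection event:
\[
-\partial_{\pp_e}\log\Pro_\pp[\Phi=0]=\frac{\Pro_\pp[e\text{ is pivotal}\mid\Phi=0]}{1-\pp_e}\le2\,\Pro_\pp[F_e\mid\Phi=0]\le2\,\Pro_\pp[F_e].
\]
Since $p_k-p_{k+1}\le2t_{k+1}$, each of $\E_\pp[\Phi]$ and $-\log\Pro_\pp[\Phi=0]$ decreases by at most $4C_0^2\,|\calL_{k+1}|\,4^{-k}t_{k+1}^3$ along the segment. Both vanish at $\pp^{(k_0)}$, so the result follows by summing over $k$. \qed

\section{Proof of Proposition \ref{prop:expl}}\label{sec:expl}

Given a scale $n$, we write
\[
B_v=(nv+[0,n)^d)\cap\Z^d\quad\text{and}\quad B_v^+=nv+\Lambda_{10n},\qquad v\in\Z^d.
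\]
We will use Chernoff's bounds in the following form. Let $Y_1,\dots,Y_J\in[0,b]$ be adapted to a filtration. If all the conditional means are at most $\mu/J$, then $\Pro[\sum Y_j\ge2\mu]\le e^{-\mu/(3b)}$. If they are all at least $\mu/J$, then $\Pro[\sum Y_j\le\mu/2]\le e^{-\mu/(8b)}$. When a sequence of trials is stopped early, we complete it with constants that satisfy these hypotheses.

\subsection{Critical clusters that avoid a sparse set}

\begin{lemma}\label{lem:blob}
There exist $\eta_0,c_1\in(0,1)$ and $C_1,M\ge1$, depending only on $d$, with the following property. Let $|v-w|\le2$, $y\in B_v+\Lambda_n$ and $K\subset\Z^d$ satisfy $\sum_{z\in K\cap B_v^+}\tau(y,z)\le\eta_0$. Let $\calC$ be the cluster of $y$ for critical percolation on $B_v^+\setminus K$. Then $\E|\calC|\le C_1n^2$ and, for every event $F$,
\[
\Pro[F]\le\frac{C_1+1}{Mn^2}\quad\Longrightarrow\quad\E\big[|\calC\cap B_w|\,1_{F^c}\big]\ge c_1n^2.
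\]
\end{lemma}

\begin{proof}
Note that $y\notin K$ since $\eta_0<1$. By \eqref{eq:tau}, $\sum_{z\in B_v^+}\tau(u,z)\le Cn^2$ for $u\in B_v^+$. So $\E|\calC|\le C_1n^2$ and, by the tree-graph inequality \cite{AN84}, $\E[|\calC|^2]\le C_1n^6$.

If $z\in B_w$, then $|y-z|\le4n$, and $y+\Lambda_{8n}\subset B_v^+$. By \eqref{eq:restr} and the BK inequality,
\[
\Pro[z\in\calC]\ge cn^{2-d}-\sum_{u\in K\cap B_v^+}\tau(y,u)\tau(u,z).
\]
Summing over $z$ gives $\E|\calC\cap B_w|\ge cn^2-C\eta_0n^2\ge2c_1n^2$ if $\eta_0$ and $c_1$ are small. Let $M=C_1(C_1+1)/c_1^2$. By the Cauchy--Schwarz inequality, $\E[|\calC|1_F]\le c_1n^2$.
\end{proof}

\begin{proof}[Proof of the first item of Proposition \ref{prop:expl}]
We may assume that $L$ is large. Take $n=L$, $v=0$ and $w=(2,0,\dots,0)$. The average over $y\in B_0$ of $\sum_{z\in K}\tau(y,z)$ is at most $C|K|n^{2-d}$. So there is a constant $b>0$ such that, whenever $|K|\le bn^{d-2}$, some $y\in B_0$ satisfies the hypothesis of Lemma \ref{lem:blob}.

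Start with $K=\emptyset$ and perform $J=\lfloor bn^{d-4}/(2C_1)\rfloor$ trials, stopping early if $|K|>bn^{d-2}$. In each trial, choose such a $y$, explore its cluster in $B_0^+\setminus K$ until it is exhausted or $\lceil Mn^4\rceil$ vertices are found, and add these vertices to $K$. Every revealed edge has an endpoint in $K$, so each trial sees fresh percolation.

By Lemma \ref{lem:blob} with $F=\{|\calC|\ge Mn^4\}$, a trial adds on average at most $C_1n^2$ vertices, of which at least $c_1n^2$ are in $B_w$. By Chernoff's bounds, with probability at least $1-2\exp(-cn^{d-6})$ we do not stop early and we reach $B_w$. In this case, $\Lambda_L\leftrightarrow\partial\Lambda_{2L}$.
\end{proof}

\subsection{Growing a sparse set from box to box}

For the second item, we grow a set $K$ of vertices connected to $S$. We keep it sparse enough for Lemma \ref{lem:blob} to apply at every step.

\paragraph{Parameters.} We will choose, in this order, small $\eta,\kappa,a\in(0,1)$, a large integer $\rho$, and large $A$ and $n_0$. All of them depend only on $d$ in the end, but the constants $C,C_2,C_3$ below do not depend on them. Let
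\[
N=an^{d-2},\quad\beta=12C_1/c_1,\quad s=7^{-d}An^{-2},\quad s'=sp_c^{d\rho}\quad\text{and}\quad J=\Big\lceil\frac{2N}{c_1s'n^2}\Big\rceil.
\]
For $n_0$ large, $J\le3N/(c_1s'n^2)$. We measure sparseness by the energy
\[
\calE(K)=\sum_{x,z\in K}g(x-z),\quad\text{where }g(x)=(\rho+|x|)^{2-d}1_{|x|\le20n}.
\]
Let $\omega$ be a critical configuration. For every $w\in\Z^d$ and every edge $e$ in $nw+\Lambda_{3n}$, let $\zeta_e^w$ be an independent Bernoulli variable of parameter $s$. Declare $e$ open if $\omega_e=1$ or $\zeta_e^w=1$ for some $w$. This is a product measure with parameters at most $p_c+7^ds\le p$, so it suffices to work with it.

\paragraph{Attempts.} Let $\mathbb V=\{v:B_v^+\subset R_L\}$. This is a box of $\Z^d$. Let $\mathbb V_0$ be its bottom face in the first direction, so that $B_v\subset S$ for $v\in\mathbb V_0$. Initially, the sites of $\mathbb V_0$ are \emph{occupied} and $K$ equals
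\[
K_0=\ell\Z^d\cap\bigcup_{v\in\mathbb V_0}B_v,\quad\text{where }\ell=\big\lfloor(n^2/a)^{1/d}/2\big\rfloor.
\]
Then $N\le|K_0\cap B_v|\le CN$ for $v\in\mathbb V_0$, and $\sum_{z\in K_0}g(x-z)\le C(\rho^{2-d}+a)$ for $x\in K_0$. We take $a$ small and $\rho$ large, so that $\sum_{x\in K_0\cap B_v}\sum_{z\in K_0}g(x-z)\le\eta N$.

As long as some occupied $v$ has a neighbour $w\in\mathbb V\setminus\mathbb V_0$ that has not been examined, we examine $w$ by an \emph{attempt} from $v$. An attempt consists of $J$ trials, described below. Each trial adds vertices of $B_v^+$ to $K$, and increases $|K|$ and $\calE(K)$ by at most $2Mn^4$. The attempt is aborted as soon as it has increased $|K|$ by more than $\beta N$ or $\calE(K)$ by more than $\eta N$. We declare $w$ occupied if the attempt is not aborted and adds at least $N$ vertices of $B_w$.

The following properties hold at all times.
\begin{enumerate}
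\item[(i)] Every vertex of $K$ is connected to $S$ in $R_L$, and every edge whose state in $\omega$ has been revealed has an endpoint in $K$.
\item[(ii)] For every $v$,
\[
|K\cap(nv+\Lambda_{30n})|\le C_2\beta N\quad\text{and}\quad\sum_{x\in K\cap B_v}\sum_{z\in K}g(x-z)\le C_2\eta N.
\]
\end{enumerate}
Property (i) will be clear from the description of a trial. For (ii), note that $2Mn^4\le\eta N$ for $n_0$ large, since $d>6$. So an attempt increases $|K|$ by at most $2\beta N$ and $\calE(K)$ by at most $2\eta N$. Only a bounded number of attempts can add a vertex to $nv+\Lambda_{30n}$. Finally, a pair $(x,z)$ in the second sum either belongs to $K_0^2$ or is counted in the energy added by one of these attempts.

\paragraph{Trials.} Consider an attempt from $v$ to $w$. Since $|K\cap B_v|\ge N$, property (ii) shows that at least $N/2$ vertices $x\in K\cap B_v$ satisfy
\begin{equation}\label{eq:good}
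\sum_{z\in K}g(x-z)\le2C_2\eta.
\end{equation}
Each trial will reveal one variable $\zeta^w_e$. For $A$ large, $J(2\rho+1)^d<N/2$. So we can choose $x$ as in \eqref{eq:good} such that no $\zeta^w_e$ with $e$ in $x+\Lambda_\rho$ has been revealed.

By \eqref{eq:tau}, the average of $\tau(y,z)$ over $y\in x+\Lambda_\rho$ is at most $C(\rho+|x-z|)^{2-d}$. We fix $\eta$ small enough that, by \eqref{eq:good}, some $y\in x+\Lambda_\rho$ satisfies the hypothesis of Lemma \ref{lem:blob}. Follow a shortest lattice path from $y$ to $x$ until it first hits $K$. Let $e$ be its last edge and let $\gamma$ be the path without this edge. So $\gamma$ avoids $K$ and has $|\gamma|\le d\rho$ edges. The trial has three steps.
\begin{enumerate}
\item Reveal $\zeta_e^w$. If it equals $0$, stop.
\item Reveal $\omega$ along $\gamma$, from $e$ towards $y$, until a closed edge is found. Add the vertices reached to $K$. If $y$ is not reached, stop. If it is reached, continue only with probability $p_c^{d\rho-|\gamma|}$.
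\item Let $\omega'$ be $\omega$ with the edges of $\gamma$ replaced by independent Bernoulli variables of parameter $p_c$. Let $\calC$ be the cluster of $y$ for $\omega'$ in $B_v^+\setminus K^{\rm old}$, where $K^{\rm old}$ is the set $K$ before the trial. Explore $\calC$ and add its vertices to $K$ one at a time. Stop when $\calC$ is exhausted, or when the number of vertices found or the energy added in this step reaches $Mn^4$.
\end{enumerate}
Step 3 takes place with conditional probability $s'$. In that case, $\omega'\le\omega$, and $\calC$ has the law considered in Lemma \ref{lem:blob}, by (i). Adding one vertex increases $\calE$ by at most $Cn^2$, so the bound $2Mn^4$ announced above holds for $n_0$ large.

\begin{lemma}\label{lem:trial}
The parameters can be chosen so that the following holds. Let $X$, $Y$ and $H$ be the increases of $|K\cap B_w|$, $|K|$ and $\calE(K)$ during a trial. Conditionally on the past,
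\[
\E[X]\ge c_1s'n^2,\qquad\E[Y]\le2C_1s'n^2\qquad\text{and}\qquad\E[H]\le\tfrac16\eta c_1s'n^2.
\]
\end{lemma}

\begin{proof}
We write $O_\rho(1)$ for quantities bounded by a constant that does not depend on $n$ or $A$. Only the vertices of $K^*=K^{\rm old}\cap(nv+\Lambda_{30n})$ interact with the new ones. We split $K^*$ according to whether $|x-z|\le\kappa n$, and we assume that $\kappa n\ge\rho$. By \eqref{eq:good} and (ii),
\begin{align}
\sum_{z\in K^*}(\rho+|x-z|)^{2-d}&=O_\rho(1),\label{eq:U2}\\
\sum_{z\in K^*}(\rho+|x-z|)^{4-d}&\le Cn^2\big(\kappa^2\eta+\kappa^{4-d}\beta a\big).\label{eq:U4}
\end{align}
Step 2 takes place with probability $s$ and adds at most $d\rho+1$ vertices, all in $x+\Lambda_\rho$. By \eqref{eq:U2}, it contributes $s\,O_\rho(1)$ to $\E[Y]$ and $\E[H]$. This is negligible with respect to $s'n^2$ for $n_0$ large. The bound on $\E[Y]$ now follows from Lemma \ref{lem:blob}.

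Condition on Step 3 taking place, and let $H'$ be the energy that would be added in this step by the whole of $\calC$. Then
\[
H'\le\calE(\calC)+2\sum_{u\in\calC}\ \sum_{z\in K^*\cup\gamma}g(u-z).
\]
By the tree-graph inequality and \eqref{eq:tau}, and since $d>6$,
\[
\E[\calE(\calC)]\le\sum_{u\in B_v^+}\tau(y,u)\sum_{z,z'}\tau(u,z)\tau(u,z')g(z-z')\le Cn^2\sum_{z\in\Z^d}(1+|z|)^{4-d}g(z)\le Cn^2\rho^{6-d}.
\]
Moreover, $\sum_u\tau(y,u)g(u-z)\le C(\rho+|y-z|)^{4-d}\le C(\rho+|x-z|)^{4-d}$. With \eqref{eq:U4}, we obtain
\[
\E[H']\le C_3n^2\big(\rho^{6-d}+\kappa^2\eta+\kappa^{4-d}\beta a\big)+O_\rho(1).
\]
We choose $\kappa$ small, then $a$ small, then $\rho$ large, and finally $n_0$ large, so that $\E[H']\le\eta c_1n^2/7$. This gives the bound on $\E[H]$.

The whole of $\calC$ is added outside the event $F=\{|\calC|\ge Mn^4\}\cup\{H'\ge Mn^4\}$. By Markov's inequality, $\Pro[F]\le(C_1+1)/(Mn^2)$. Lemma \ref{lem:blob} then gives the bound on $\E[X]$.
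\end{proof}

\begin{proof}[Proof of the second item of Proposition \ref{prop:expl}]
By Lemma \ref{lem:trial}, we can apply Chernoff's bounds to the $J$ trials of an attempt, with $b=2Mn^4$ and with $\mu=2N$, $\beta N/2$ and $\eta N/2$ for $X$, $Y$ and $H$ respectively. Conditionally on the past, each examined site is therefore occupied with probability at least $1-q$, where $q=\exp(-cn^{d-6})$.

We now add one more layer of sites on top of $\mathbb V$. If $w$ is an occupied site of the top face, we declare the site above it occupied when some vertex of $K\cap B_w$ is joined to $\gh$ by an open edge. Since $B_w\subset\{x_1\ge L\}$, this has conditional probability at least $1-e^{-hN}\ge1-q$, after decreasing $c$. By (i), $S\leftrightarrow\gh$ as soon as the new layer contains an occupied site.

By the usual comparison for sequential explorations \cite[Lemma 1]{GM90}, $\Pro_{p,h}[S\nleftrightarrow\gh]$ is at most the probability that the enlarged box is not crossed from bottom to top, for independent site percolation of parameter $1-q$. Let $k=\lceil L/n\rceil$. This box has height at most $6k$ and its other sides have at least $k$ sites. It thus contains $k^{d-2}$ disjoint vertical planar slices. A slice that is not crossed contains a self-avoiding $*$-path of $k$ closed sites that starts on its left side. For $n_0$ large, this has probability at most $6k(8q)^k\le q^{k/2}$. The slices are independent, so
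\[
\Pro_{p,h}[S\nleftrightarrow\gh]\le q^{k^{d-1}/2}\le\exp(-cn^{-5}L^{d-1}).\qedhere
\]
\end{proof}

\section{A consequence for finite clusters}\label{sec:cons}

Let $\calC_0$ be the cluster of the origin. We need the Wulff construction for percolation, which is due to Cerf \cite{Cer06}. For $d\ge3$ and $p\in(p_c,1)$, the surface tension can be defined in every direction. It extends to a norm $\sigma_p$ on $\mathbb R^d$ that is invariant under the symmetries of $\Z^d$ and equals $\sigma(p)$ at $(1,0,\dots,0)$. Moreover,
\begin{equation}\label{eq:wulff}
I(p):=\lim_{k\to\infty}-\frac{\log\Pro_p[k\le|\calC_0|<\infty]}{k^{(d-1)/d}}=\inf_U\int_{\partial U}\sigma_p(\nu_U),
\end{equation}
where $U$ ranges over the sets of finite perimeter and volume $1/\theta(p)$, and $\nu_U$ is the outer normal.

\begin{corollary}\label{cor:wulff}
Let $d\ge11$. For $p\in(p_c,1/2]$, we have $I(p)\asymp(p-p_c)^{3/2+1/d}$.
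\end{corollary}

\begin{proof}
By symmetry and convexity, $\sigma(p)\|u\|_\infty\le\sigma_p(u)\le\sigma(p)\|u\|_1$. So \eqref{eq:wulff} and the isoperimetric inequality give $I(p)\asymp\sigma(p)\theta(p)^{-(d-1)/d}$. We have $\theta(p)\ge(p-p_c)/2$ by the mean-field bound (see \cite[Theorem 1.4]{Van22}), and $\theta(p)\le C(p-p_c)$ by Lemma \ref{lem:arm}. We conclude with Theorem \ref{thm:main}.
\end{proof}

\begin{remark}
On trees, the exponential factor in the tail of finite clusters is governed by the single variable $(p-p_c)^2k$. If this were true on $\Z^d$ for all $k$, then $I(p)$ would be of order $(p-p_c)^{2-2/d}$. The two exponents $2-2/d$ and $3/2+1/d$ agree only when $d=6$. So Corollary \ref{cor:wulff} shows that this one-variable scaling fails for very large finite clusters in high dimensions.
\end{remark}

\footnotesize
\begin{thebibliography}{DER{\etalchar{+}}26}
\providecommand{\etalchar}[1]{$^{#1}$}

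\bibitem[AB87]{AB87} M.~Aizenman and D.~J. Barsky. Sharpness of the phase transition in percolation models. \emph{Comm. Math. Phys.}, 108, 1987.

\bibitem[ACC+83]{ACCFR83} M.~Aizenman, J.~T. Chayes, L.~Chayes, J.~Fr\"ohlich and L.~Russo. On a sharp transition from area law to perimeter law in a system of random surfaces. \emph{Comm. Math. Phys.}, 92, 1983.

\bibitem[Aiz97]{Aiz97} M.~Aizenman. On the number of incipient spanning clusters. \emph{Nuclear Phys. B}, 485, 1997.

\bibitem[AN84]{AN84} M.~Aizenman and C.~M. Newman. Tree graph inequalities and critical behavior in percolation models. \emph{J. Stat. Phys.}, 36, 1984.

\bibitem[CC86]{CC86} J.~T. Chayes and L.~Chayes. Bulk transport properties and exponent inequalities for random resistor and flow networks. \emph{Comm. Math. Phys.}, 105, 1986.

\bibitem[Cer06]{Cer06} R.~Cerf. \emph{The Wulff crystal in Ising and percolation models}. Lecture Notes in Mathematics 1878, Springer, 2006.

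\bibitem[CH20]{CH20} S.~Chatterjee and J.~Hanson. Restricted percolation critical exponents in high dimensions. \emph{Comm. Pure Appl. Math.}, 73, 2020.

\bibitem[DER+26]{DERST26} S.~Diskin, P.~Easo, R.~Ramanan Radhakrishnan, B.~Sudakov and V.~Tassion. Supercritical sharpness of percolation. arXiv:2603.03257, 2026.

\bibitem[DM23]{DM23} V.~Dewan and S.~Muirhead. Upper bounds on the one-arm exponent for dependent percolation models. \emph{Probab. Theory Related Fields}, 185, 2023.

\bibitem[FH17]{FH17} R.~Fitzner and R.~van der Hofstad. Mean-field behavior for nearest-neighbor percolation in $d>10$. \emph{Electron. J. Probab.}, 22, 2017.

\bibitem[GHL26]{GHL26} C.~Gu, T.~Hutchcroft and X.~Li. Diffusivity and metric exponents for slightly supercritical percolation in high dimensions. arXiv:2611.30115, 2026.

\bibitem[GM90]{GM90} G.~R. Grimmett and J.~M. Marstrand. The supercritical phase of percolation is well behaved. \emph{Proc. Roy. Soc. London Ser. A}, 430, 1990.

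\bibitem[Gri99]{Gri99} G.~R. Grimmett. \emph{Percolation}. Springer, second edition, 1999.

\bibitem[Har08]{Har08} T.~Hara. Decay of correlations in nearest-neighbor self-avoiding walk, percolation, lattice trees and animals. \emph{Ann. Probab.}, 36, 2008.

\bibitem[Kes87]{Kes87} H.~Kesten. Surfaces with minimal random weights and maximal flows: a higher dimensional version of first-passage percolation. \emph{Illinois J. Math.}, 31, 1987.

\bibitem[KN11]{KN11} G.~Kozma and A.~Nachmias. Arm exponents in high dimensional percolation. \emph{J. Amer. Math. Soc.}, 24, 2011.

\bibitem[Men86]{Men86} M.~V. Menshikov. Coincidence of critical points in percolation problems. \emph{Soviet Math. Dokl.}, 33, 1986.

\bibitem[RT10]{RT10} R.~Rossignol and M.~Th\'eret. Lower large deviations and laws of large numbers for maximal flows through a box in first passage percolation. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 46, 2010.

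\bibitem[Van22]{Van22} H.~Vanneuville. Sharpness of Bernoulli percolation via couplings. arXiv preprint, 2022.

\end{thebibliography}

\end{document}
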